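\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\Ob}{\mathcal O}
\newcommand{\Ps}{\mathcal P}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}

\begin{document}

\title{Boundary regularity for the nonlocal Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a nonlocal version of the Hardt--Simon boundary regularity theorem. Where the exterior datum meets the boundary of the domain, a nonlocal minimal surface either sticks to the boundary or is tangent to its datum, and interior singularities do not reach the boundary. This holds in every dimension when the order is close to the classical one, and for every order outside a set of dimension at most $n-3$. For generic data the surface sticks at almost every point.
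\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the behavior of nonlocal minimal surfaces at the boundary of the domain in which they minimize. For $s\in(0,\frac12)$, the $s$-perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS} is
$$\Ps_\Omega(E):=L(E\cap\Omega,\C E)+L(E\setminus\Omega,\C E\cap\Omega),\qquad L(A,B):=\int_A\int_B\frac{dx\,dy}{|x-y|^{n+2s}},$$
where $\C E$ is the complement of $E$.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded $C^2$ domain. Let $E_0$ be a set whose boundary is of class $C^2$ near $\p\Omega$ and meets $\p\Omega$ transversally along
$$\Gamma:=\p\Omega\cap\p E_0.$$
A \emph{minimizer} is a set $E$ which minimizes $\Ps_\Omega$ among the sets equal to $E_0$ outside $\Omega$. The $(n-2)$-dimensional manifold $\Gamma$ plays the role of the contour in the classical Plateau problem.

The constraint can be written as
$$\Ob^-:=E_0\setminus\Omega\ \subset\ E\ \subset\ E_0\cup\Omega=:\Ob^+,$$
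so this is a double obstacle problem. Near a point of $\p\Omega\setminus\Gamma$ only one obstacle is present, and it is smooth. There $\p E$ is a $C^{1,\frac12+s}$ surface, by the theorem of Caffarelli, De Silva and Savin \cite{CDS}. Along $\Gamma$ the two obstacles touch and both have a corner. Our results describe what happens at these points.

\begin{defn}
Let $z\in\Gamma$ and let $P_z$ be the tangent half-space of $E_0$ at $z$. We call $z$ a \emph{sticking point} if $E$ coincides with $\Ob^-$ or with $\Ob^+$ near $z$. We call $z$ a \emph{tangency point} if, for some $C$,
$$\operatorname{dist}(x,\p P_z)\le C|x-z|^{1+\frac s2}\qquad\mbox{for all }x\in E\triangle P_z.$$
The remaining points of $\Gamma$ form the \emph{boundary singular set} $S=S(E)$.
\end{defn}

\begin{thm}\label{T1}
Let $s\in(0,\frac12)$ and let $E$ be a minimizer. Then $S$ is closed, has Hausdorff dimension at most $n-3$, and is empty if $n=2$. In a neighborhood of $\p\Omega\setminus S$, the set $\p E\setminus\Gamma$ is locally a $C^{1,\frac12+s}$ surface, which is smooth inside $\Omega$.
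\end{thm}

Hardt and Simon \cite{HS} proved that area minimizing hypersurfaces have no boundary singularities in any dimension. The same is true of nonlocal minimizers when $s$ is close to $\frac12$.

\begin{thm}\label{T2}
Given $n\ge2$ and $\theta>0$ there is $s_0<\frac12$ with the following property. If $s_0<s<\frac12$ and the angle between $\p\Omega$ and $\p E_0$ is at least $\theta$, then $S=\emptyset$ for every minimizer. In particular, the singular set of $\p E\cap\Omega$ is a compact subset of $\Omega$.
\end{thm}

Interior singularities do occur. They exist for all $s$ when $n\ge8$ \cite{dPW}, and for small $s$ when $n=7$ \cite{Pa}.

A classical minimal surface is attached to its contour. For nonlocal surfaces this is exceptional, whatever the order and the dimension.

\begin{thm}\label{T3}
Let $s\in(0,\frac12)$. Let $E_0^t$, $t\in[0,1]$, be data which agree with $E_0$ near $\p\Omega$, and assume that
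$$E_0^t\subset E_0^{t'},\qquad |E_0^{t'}\setminus(E_0^t\cup\Omega)|>0\qquad\mbox{for }t<t'.$$
Let $E^t$ be any corresponding minimizers. Then each $z\in\Gamma$ is a tangency point of $E^t$ for at most one $t$. For all but countably many $t$, the sticking points of $E^t$ form an open subset of $\Gamma$ of full $\mathcal H^{n-2}$ measure.
\end{thm}

Sticking was discovered by Dipierro, Savin and Valdinoci \cite{DSV1}, who then developed a boundary theory for \emph{graphs} in cylindrical domains. In the plane they proved that continuity at the boundary implies differentiability, and that sticking is generic \cite{DSV2}. See \cite{DSV3} for graphs in $\R^3$. In \cite{DSV4} they showed that the trace of a graph is $C^{1,\gamma}$ at its points of discontinuity, and that the graph is differentiable at its points of continuity. Thus the alternative between sticking and tangency is due to them in the case of graphs. We are not aware of an earlier regularity theorem at $\Gamma$ for general minimizers. We do not know whether $S$ can be nonempty when $n\ge3$ and $s$ is far from $\frac12$.

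The main difficulty is that flatness does not improve at $\Gamma$. As in \cite{DSV2}, the linearized problem has the solution $(x_1)_+^{\frac12+s}$, whose slope is unbounded. A surface that is very flat at one scale will therefore typically lose its flatness at a smaller scale, and without a graph structure it could be singular there. We follow the growing mode with summable errors, and we prove that the limit at the scale where flatness is lost depends on two variables only. Theorem \ref{T1} then follows by dimension reduction. For Theorem \ref{T2} we let $s\to\frac12$, as Caffarelli and Valdinoci \cite{CV2} did in the interior. Every half-plane solves the limit problem, and a barrier shows that only three of these solutions persist for $s<\frac12$.

Section 2 contains the basic properties of the double obstacle problem and the classification of planar cones. Flat solutions are studied in Section 3, which ends with the proof of Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are proved in Sections 4 and 5.

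\section{The double obstacle problem}

We set $\sigma:=\frac12+s$, and we write $x=(x',x_n)=(x_1,x'',x_n)$ and $D_r:=B_r'\times(-r,r)$. Sets are identified with their measure theoretic interior. After a rigid motion, the tangent half-spaces of $E_0$ and $\Omega$ at a point of $\Gamma$ are
$$P:=\{x_n<0\},\qquad H:=\{x_1>ax_n\},\qquad |a|\le A,$$
where $A$ is the cotangent of the least angle between $\p\Omega$ and $\p E_0$. The tangent objects to $\Gamma$ and $\Ob^\pm$ are
$$Z:=\{x_1=x_n=0\},\qquad W^-:=P\setminus H,\qquad W^+:=P\cup H.$$
We call $P,W^-,W^+$ the \emph{trivial cones}. The vector $w:=ae_1+e_n$ is tangent to $\p H$. A constant is universal if it depends only on $n,s,A$.

\begin{defn}
We say that $E$ is a \emph{$\delta$-solution} if it equals $E_0$ outside $\Omega$, it minimizes the $s$-perimeter in every bounded open subset of $\Omega$, and the data satisfy the following condition. The sets $\Omega$, $E_0$ have tangent half-spaces $H$, $P$ at $0$, and in $B_{1/\delta}$ their boundaries are graphs over $\p H$, $\p P$ with second derivatives bounded by $\delta$. If $\delta=0$, so that $\Omega=H$ and $E_0=P$, we call $E$ a \emph{global solution}.
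\end{defn}

If $E$ is a minimizer and $z\in\Gamma$, then $(E-z)/r$ is a $Cr$-solution up to a rotation. Such rotations will be understood. The limits as $r\to0$ are the \emph{blow-ups} at $z$. For global solutions, the limits as $r\to\infty$ are the \emph{blow-downs}.

The fractional curvature of $E$ at $x\in\p E$ is
$$K_E(x):=p.v.\int_{\R^n}\frac{\chi_E(y)-\chi_{\C E}(y)}{|x-y|^{n+2s}}\,dy.$$
Since one-sided perturbations are admissible away from each obstacle, Theorem 5.1 in \cite{CRS} gives
\be\label{EL}
\begin{aligned}
&K_E(x)\le0&&\mbox{if $x\notin\ov{\C\Ob^+}$ and $E$ contains a ball tangent at $x$},\\
&K_E(x)\ge0&&\mbox{if $x\notin\ov{\Ob^-}$ and $\C E$ contains a ball tangent at $x$}.
\end{aligned}
\ee

We use Theorems 1.1, 2.6 and 2.7 of \cite{CDS} in the following form.

\begin{thm}[\cite{CDS}]\label{cds}
(a) If $F$ minimizes $\Ps_{B_1}$ among the sets which contain a given $C^2$ domain in $B_1$, then $\p F$ is a $C^{1,\sigma}$ surface near each contact point in $B_1$.

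(b) Let $\beta<1$. Assume that $F$ minimizes $\Ps_{B_1}$ and
$$(F\triangle P)\cap B_1\subset\{|x_n|\le\eps\},\qquad \int_{\C B_1}\frac{|\chi_F-\chi_P|}{|x|^{n+2s+1}}\,dx\le\eps.$$
If $\eps\le\eps_0(n,s,\beta)$, then $\p F\cap B_{1/2}$ is the graph of a function with $C^{1,\beta}$ norm at most $C\eps$.

(c) For $\beta<\sigma$, part (b) also holds for minimizers constrained to contain $\{x_n<\varphi(x')\}$, provided that $|D^2\varphi|\le\eps$.
\end{thm}

The graph in (b) is smooth by \cite{BFV}. In the plane, $s$-minimal boundaries have no interior singular points by \cite{SV}.

\begin{lem}\label{comp}
Let $E_j$ be $\delta_j$-solutions with $\delta_j\to0$. Then a subsequence converges in $L^1_{loc}$ to a global solution $E$. Moreover $\ov{E_j}\to\ov E$ and $\ov{\C E_j}\to\ov{\C E}$ locally in the Hausdorff distance.
\end{lem}

\begin{proof}
We may assume that $a_j\to a$. Fix $R$ and let $U:=H\cap B_R$. Using the defining functions of the data as coordinates, we find maps $\Phi_j$ of $\R^n$ with $\Phi_j(0)=0$ and $\operatorname{Lip}(\Phi_j-id)\to0$, which carry $(H,P)$ to the data of $E_j$ in $B_{2R}$. Let $\tilde E_j:=\Phi_j^{-1}(E_j)$. For any set $F$, minimality gives
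$$\Ps_U(\tilde E_j)\le(1+o(1))\,\Ps_U\big((F\cap U)\cup(\tilde E_j\setminus U)\big).$$
The choice $F=\emptyset$ bounds the energies and yields a limit $E$. If $F=E$ outside $U$, the right hand side tends to $\Ps_U(F)$ by dominated convergence, because $L(U,\C U)<\infty$. By Fatou's lemma $E$ is a global solution. Taking $F=E$ we see also that the energies converge.

The Hausdorff convergence follows from the density estimate
\be\label{dens}
|E_j\cap B_r(x)|\ge cr^n,\qquad x\in\p E_j\cap B_R,\quad r\le1,
\ee
and its analogue for $\C E_j$. If $B_{r/2}(x)$ meets $\Ob^-$, then \eqref{dens} holds by transversality. Otherwise the sets $E_j\setminus B_\rho(x)$ with $\rho<r/2$ are admissible, and these are the only competitors used in the proof of the interior estimate \cite[Theorem 4.1]{CRS}.
\end{proof}

\begin{lem}\label{mono}
Let $E$ be a global solution. Its blow-ups at points of $Z$ and its blow-downs are cones. If $P$ is both a blow-up at $0$ and a blow-down, then $E=P$.
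\end{lem}

\begin{proof}
The monotonicity formula \cite[Section 8]{CRS} states that the scaled energy in $B_r$ of the extension of $\chi_E-\chi_{\C E}$ is nondecreasing in $r$, and is constant only for cones. Its proof compares $E$ with sets obtained by moving points along rays from the center. If the center is on $Z$ these sets are admissible, since $W^\pm$ are cones. Hence the formula holds for global solutions. The scaled energy passes to the limit as in \cite[Section 9]{CRS}, by the convergence of the energies in Lemma \ref{comp}. Both statements follow.
\end{proof}

Next we show that sticking is stable under perturbations.

\begin{lem}\label{stick}
There is a universal $\eta>0$ such that, if $E$ is a $\delta$-solution with $\delta\le\eta$ and $|(E\triangle W^-)\cap B_{1/\eta}|\le\eta$, then $E=\Ob^-$ in $B_1$. The same holds for $W^+$ and $\Ob^+$.
\end{lem}

\begin{proof}
Assume that $E_j\to W^-$, $\delta_j\to0$, and that there are points $y_j\in E_j\cap\Omega_j\cap B_1$. Choose a closed unit ball in $\Omega_j$ which contains $y_j$, and let $x_j$ be the point of $\ov{E_j}$ closest to its center. Then $x_j\in\p E_j\cap\Omega_j$. By Lemma \ref{comp}, $\C E_j$ contains a ball of radius $\frac12$ tangent at $x_j$, and a subsequence of $x_j$ converges to a point $x\in\p H$.

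The contribution of $B_\rho(x_j)$ to $K_{E_j}(x_j)$ is at most $C\rho^{1-2s}$. We pass to the limit in the rest of the integral, and subtract the curvature of $\C H$, which is zero. From \eqref{EL} we get
$$0\le C\rho^{1-2s}-2\int_{\C W^+\setminus B_\rho(x)}\frac{dy}{|x-y|^{n+2s}}.$$
This is false for small $\rho$. For $W^+$ we take complements.
\end{proof}

The last result of this section adapts the translation argument of Savin and Valdinoci \cite{SV}. Translations do not preserve the datum, so the first order terms have to be cancelled in a different way.

\begin{lem}\label{plane}
A global solution which is a cone, and is invariant under the translations along $Z$, is trivial.
\end{lem}

\begin{proof}
The cross section is a global solution in $\R^2$. To see this, multiply a planar perturbation by a cube of side $R$ in $Z$. The lateral boundary of the cube produces an error $O(R^{n-2-2s})$, which is negligible as $R\to\infty$. So let $n=2$. By \cite{SV} and Theorem \ref{cds}(a), $\p E$ consists of finitely many rays. Let $\nu$ be the outer normal. We claim that $\nu\cdot w\ge0$ on each ray.

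Take $0\le\eta\in C_c^\infty(B_1)$ with $\eta=1$ in $B_{1/2}$, and for small $t>0$ set
$$\Phi:=id+t\eta w,\qquad E^+:=\Phi(E),\qquad M:=E\cup E^+.$$
Since $\Phi(H)=H$ and $\Phi(P)\supset P$, both $E\cap E^+$ and $\Phi^{-1}(M)$ are admissible. We write $\Ps=\Ps_{B_1}$ and use the identity
\be\label{cut}
\Ps(E)+\Ps(E^+)=\Ps(E\cap E^+)+\Ps(E\cup E^+)+2L(E\setminus E^+,E^+\setminus E).
\ee
Together with the minimality of $E$, it gives
\be\label{I}
2L(E\setminus E^+,E^+\setminus E)\le I(E^+)-I(M),\qquad I(F):=\Ps(F)-\Ps(\Phi^{-1}F).
\ee
By a change of variables, $I(F)=\int_F\int_{\C F}k$, where
$$k(x,y)=\frac{t}{|x-y|^{2+2s}}\ g_t\Big(x,y,\frac{x-y}{|x-y|}\Big).$$
The function $g_t$ is bounded and Lipschitz uniformly in $t$. It vanishes if $x,y$ are both in $B_{1/3}$ or both outside $B_1$.

Away from the origin, $M=\Phi^{-1}(E^+)$ near the rays with $\nu\cdot w<0$, and $M=E^+$ elsewhere. Hence, for a suitable fixed cutoff function $\zeta$, the map $\Psi:=id+\zeta(\Phi^{-1}-id)$ satisfies
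$$\Psi(E^+)\triangle M\subset B_{1/4},\qquad|\Psi(E^+)\triangle M|\le Ct.$$
As $\int|k(x,y)|\,dy\le Ct$ for $x\in B_{1/4}$, we have $|I(M)-I(\Psi(E^+))|\le Ct^2$. Moreover $\|\Psi-id\|_{C^1}\le Ct$, so the change of variables $\Psi$ alters $k$ by at most $Ct^2|x-y|^{-2-2s}$. Thus $|I(\Psi(E^+))-I(E^+)|\le Ct^2$.

The right hand side of \eqref{I} is therefore $O(t^2)$. We divide by $t^{2-2s}$, dilate by $1/t$ and let $t\to0$, to obtain
$$L\big(E\setminus(E+w),(E+w)\setminus E\big)=0.$$
The second set contains a half-strip outside $H$. Hence $E\subset E+w$, and the claim follows.

On consecutive rays inside $H$ the sign of $\nu\cdot w$ alternates, so there is at most one such ray. If there is none, then $E=W^\pm$. If there is one, then $E$ is a sector with $K_E=0$ on one of its sides, hence $E=P$.
\end{proof}

\section{Flat solutions}

In this section we study solutions close to $P$ and prove Theorem \ref{T1}. For a $\delta$-solution $E$ we define the height and the excess
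$$h(r):=\sup_{(E\triangle P)\cap D_r}|x_n|,\qquad e(r):=\max\Big\{(\delta r)^s,\ \sup_{R\ge r}\Big(\frac rR\Big)^s\frac{h(R)}R\Big\}.$$
The excess is invariant under scaling, and
\be\label{ecomp}
\lambda^se(r)\le e(\lambda r)\le\lambda^{-1}e(r)\qquad\mbox{for }0<\lambda\le1.
\ee
The linearization of $K_E$ at $P$ is twice the operator
$$\Delta^\sigma u(x'):=p.v.\int_{\R^{n-1}}\frac{u(y')-u(x')}{|y'-x'|^{n+2s}}\,dy'.$$
We first approximate a flat solution by a solution of the linear problem. It is important that the relative error is a power of the flatness.

\begin{lem}\label{approx}
There are universal $\eps_0,\gamma,C>0$ such that, if $\eps:=e(1)\le\eps_0$, then for some $b$ with $|b|\le C\eps$ we have
$$\{x_n<b\,(x_1)_+^\sigma-\omega\}\subset E\subset\{x_n<b\,(x_1)_+^\sigma+\omega\}\quad\mbox{in }D_{1/2},$$
where $\omega:=C\eps(|x'|^{1+\sigma}+\eps^\gamma)$.
\end{lem}

\begin{proof}
We may assume $\eps>0$. The hypothesis gives $\delta\le\eps^2$ and $h(R)\le\eps R^{1+s}$ for $R\ge1$. Set $d:=\eps^{1/8}$ and $T:=\eps^{-1/2}$.

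\medskip

\textbf{Step 1 -- Linearization.} Let $F$ be any set whose height is at most $C\eps R^{1+s}$ for $R\ge1$. Define
$$u_F(y'):=\int_{-T}^T(\chi_F-\chi_P)(y',y_n)\,dy_n\quad\mbox{in }B_T',\qquad u_F:=0\quad\mbox{outside }B'_T.$$
Let $x\in\p F\cap D_3$. Assume that in $B'_{cd}(x')\times(-T,T)$ the set $F$ is the subgraph of $u_F$, with $\|\nabla u_F\|_{C^\sigma}\le C\eps^{3/4}$. We claim that
\be\label{lin}
|K_F(x)-2\Delta^\sigma u_F(x')|\le C\eps^{1+\frac s2}.
\ee

Indeed, with $P_x:=\{y_n<x_n\}$ we have
$$K_F(x)=2\,p.v.\int\frac{\chi_F-\chi_{P_x}}{|y-x|^{n+2s}}\,dy.$$
The complement of $D_T$ contributes at most $C\eps T^{-s}$, and so does the complement of $B_T'$ in $\Delta^\sigma u_F$. On $(F\triangle P_x)\cap D_T$ we have $|y_n-x_n|\le C\eps^{3/4}|y'-x'|$. Hence we may replace $|y-x|$ by $|y'-x'|$ with a relative error $C\eps^{3/2}$, and integration in $y_n$ then produces $u_F(y')-u_F(x')$.

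It remains to bound the integral of the absolute value. Over $|y'-x'|\ge cd$ it is at most $C\eps d^{-1-2s}\le C\eps^{3/4}$. Over $|y'-x'|<cd$ we first replace $P_x$ by the tangent half-space of $F$, which by symmetry changes neither principal value. The integral is then at most $C\eps^{3/4}$, since $\sigma>2s$. This proves \eqref{lin}.

\medskip

\textbf{Step 2 -- A barrier.} Fix $y\in Z\cap B_2$ and let
$$\varphi(x'):=M(x_1+d)_+^{1/2}+\zeta(x'-y').$$
Here $\zeta\ge0$ is smooth, vanishes in $B'_{1/4}$, and equals a large multiple of $(1+|x'|^2)^{\frac{1+s}2}$ outside $B'_{1/2}$. Since $0<\frac12<\sigma$, we have $\Delta^\sigma(x_1)_+^{1/2}=-c\,x_1^{1/2-2\sigma}$ for $x_1>0$, with $c>0$. So we can choose $M$ universal such that
$$\Delta^\sigma\varphi\le-1\quad\mbox{in }B_3'\cap\{x_1>-d\}.$$

Let $t$ be the supremum of $x_n-\eps\varphi(x')$ over $E\cap D_T$. We claim that $t\le C\delta$. If not, the supremum is attained at a point $x\in\p E$ with $|x'-y'|\le\frac12$ and $x\notin\ov{E_0}$. Then $x\in\ov\Omega$, and so $x_1\ge-C\eps\ge-d/2$. We apply \eqref{EL} to $E$ and \eqref{lin} to $F:=E\cup\{x_n<\eps\varphi+t\}$, and find
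$$0\le K_E(x)\le K_F(x)\le-2\eps+C\eps^{1+\frac s2},$$
a contradiction. The same argument applies from below. Thus
\be\label{bar1}
|x_n|\le\eps\varphi(x')+C\delta\quad\mbox{on }(E\triangle P)\cap D_T.
\ee
Since $y$ is arbitrary, we deduce that
\be\label{bar2}
|x_n|\le C\eps\big((x_1)_++d\big)^{1/2}\quad\mbox{on }(E\triangle P)\cap D_2.
\ee

\medskip

\textbf{Step 3 -- Comparison with the linear problem.} Let $u:=u_E$. We apply Theorem \ref{cds}(b) in balls of radius $cd$, where the flatness is $C\eps/d$. It shows that over $B'_{3/2}\cap\{x_1>d/2\}$ the surface $\p E$ is the smooth graph of $u$, with $\|\nabla u\|_{C^\sigma}\le C\eps d^{-2}=C\eps^{3/4}$. Let $U:=B_1'\cap\{x_1>0\}$. By \eqref{lin},
$$|\Delta^\sigma u|\le C\eps^{1+\frac s2}\quad\mbox{in }U\cap\{x_1>d\}.$$

Let $v$ be the solution of
$$\Delta^\sigma v=0\ \mbox{ in }U,\qquad v=0\ \mbox{ in }B_1'\setminus U,\qquad v=u\ \mbox{ outside }B_1'.$$
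By \eqref{bar1} and comparison, $|v|\le\eps\varphi+C\delta$ for each $y$. Hence $|u-v|\le C\eps d^{1/2}$ outside $U\cap\{x_1>d\}$. The maximum principle gives
$$|u-v|\le C\eps^{1+\gamma},\qquad\gamma:=\min\{s/2,1/16\}.$$

The quotient $v/x_1^\sigma$ is Lipschitz in $U\cap B'_{1/2}$ with norm at most $C\eps$, see \cite{G,RS}. If $b$ is its value at $0$, then $|v-b\,(x_1)_+^\sigma|\le C\eps|x'|^{1+\sigma}$ in $B'_{1/2}$. This proves the lemma in $\{x_1>d\}$. In $\{x_1\le d\}$ it follows from \eqref{bar2}.
\end{proof}

We now iterate. As $r$ decreases, the excess first decays and then grows exactly like $r^{\sigma-1}$.

\begin{lem}\label{iter}
There are universal $\eps_1,C$ with the following property. If $e\le\eps_1$ on $(r_1,r_0]$, then there is $\rho\in[r_1,r_0]$ such that, for $r\in(r_1,r_0]$,
\begin{align}
&e(r)\le C(r/r_0)^{s/2}e(r_0)&&\mbox{if }r\ge\rho,\label{decay}\\
&C^{-1}e(\rho)\le(r/\rho)^{1-\sigma}e(r)\le Ce(\rho),\quad e(\rho)>0,&&\mbox{if }r<\rho.\label{growth}
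\end{align}
\end{lem}

\begin{proof}
We fix a small $\lambda$ and then a much smaller $\eps_1$. Set $\Lambda:=\lambda^{\sigma-1}$ and $e_k:=e(\lambda^kr_0)$. Let $b_k$ be given by Lemma \ref{approx} for $E/(\lambda^kr_0)$. We consider the indices $k$ with $\lambda^kr_0>r_1$.

If $\eps_1^\gamma\le\lambda^2$, the height of $E/(\lambda^kr_0)$ in $D_t$ is at most $|b_k|t^\sigma+Ce_kt^{1+s}$ for all $t\ge\lambda$. Therefore
\be\label{r1}
e_{k+1}\le\Lambda|b_k|+C_1\lambda^se_k,
\ee
with $C_1$ independent of $\lambda$.

Next we apply Lemma \ref{approx} at the scales $k$ and $k+1$ to a point of $\p E$ over $x'=\tau\lambda^{k+1}r_0(1,0,\dots,0)$. This gives
$$|b_{k+1}-\Lambda b_k|\,\tau^\sigma\le C(\lambda)\,e_k(\tau^{1+\sigma}+e_k^\gamma).$$
With the choice $\tau^{1+\sigma}=e_k^\gamma$ we obtain
\be\label{r2}
|b_{k+1}-\Lambda b_k|\le C(\lambda)\,e_k^{1+\gamma/2}.
\ee

Choose $\lambda$ so that $(1+C_1)\lambda^s\le\lambda^{s/2}$ and $\Lambda\ge4$. Call $k$ \emph{steep} if $\Lambda|b_k|>\lambda^se_k$. If $k$ is not steep, then $e_{k+1}\le\lambda^{s/2}e_k$ by \eqref{r1}. If $k$ is steep, then $e_k$ is comparable to $|b_k|$, and \eqref{r2} gives
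$$b_{k+1}=\Lambda b_k(1+\theta_k),\qquad|\theta_k|\le C|b_k|^{\gamma/2}\le1/2.$$
In this case $e_{k+1}\le2(1+C_1)|b_{k+1}|$ by \eqref{r1}, so $k+1$ is steep as well.

From the first steep index on, $|b_k|$ at least doubles at each step. Hence $\sum|\theta_k|\le C\eps_1^{\gamma/2}$, and $\Lambda^{-k}|b_k|$ varies by a bounded factor. We let $\rho$ be the scale of the first steep index, or $\rho=r_1$ if there is none. The intermediate radii are covered by \eqref{ecomp}.
\end{proof}

The next proposition classifies the limits at the scale where flatness is lost.

\begin{prop}\label{global}
Let $E$ be a global solution with $e(r)\le\eps_1$ for all large $r$. Then $E$ is invariant under the translations along $Z$. If $E\ne P$, then $0$ is a sticking point.
\end{prop}

\begin{proof}
Assume that $E\ne P$, so that $e>0$. After a dilation, $e\le\eps_1$ on $(1,\infty)$.

\medskip

\textbf{Step 1 -- A bound which is uniform along $Z$.} For fixed $r>1$, inequality \eqref{decay} fails when $r_0$ is large. By \eqref{growth}, the values of $r^{1-\sigma}e(r)$ on $(1,\infty)$ are then comparable to each other. In particular $e(r)\le Cr^{\sigma-1}$.

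Let $e_z$ be the excess centered at $z\in Z$. For $r>1+|z|$ we have $e_z(r)\le Cr^{\sigma-1}$, with $C$ independent of $z$. Let $(r_z,\infty)$ be the largest interval of this form on which $e_z\le\eps_1$. By the argument above, the bound $e_z(r)\le Cr^{\sigma-1}$ extends to this whole interval. If $r_z>0$, then $e_z(2r_z)\ge c\eps_1$ by \eqref{ecomp}, and hence $r_z\le C$. We conclude that
\be\label{unif}
|x_n|\le C(1+|x_1|)^\sigma\quad\mbox{on }E\triangle P.
\ee

\medskip

\textbf{Step 2 -- Translation invariance.} Let $v:=tw+z$ with $t>0$ and $z\in Z$. The set $E':=E+v$ is a minimizer in $H$ with datum $P+v\supset P$. Define
$$N:=E\setminus E'\subset H,\qquad N':=E'\setminus E\supset\{0<x_n<t\}\setminus\ov H.$$
We show that $|N|=0$.

By \eqref{unif} and Theorem \ref{cds}(b), far from $\p H$ the surface $\p E\cap H$ is smooth and its normal tends to $e_n$ uniformly. There $\nu\cdot v>0$, so one cannot leave $E$ by moving in the direction $-v$. Since $v$ is parallel to $\p H$, the set $N$ stays at a bounded distance from $\p H$. By \eqref{unif} it lies in a tube
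$$\mathcal T:=\{\operatorname{dist}(x,Z)\le M\},\qquad M=M(v).$$

Let $N_r:=N\cap B_r$. We compare $E$ with $E\setminus N_r$, and $E'$ with $E'\cup N_r$:
$$L(N_r,\C E)\le L(N_r,E\setminus N_r),\qquad L(N_r,E')\le L(N_r,\C E'\setminus N_r).$$
Adding these inequalities and cancelling the common finite terms, we find
$$L(N_r,N')\le L(N_r,N\setminus B_r).$$
The left hand side is at least $c(v)|N_r|$, because $N\subset\mathcal T$ and $N'$ contains a half-slab. We average over $r\in(R,2R)$ and obtain
$$c(v)|N_R|\le\frac1R\int_{N_{2R}}\int_{\mathcal T}\frac{|x-y|}{|x-y|^{n+2s}}\,dy\,dx\le\frac{C(v)}R\,|N_{2R}|.$$
Since $|N_R|\le CR^n$, iteration gives $|N|=0$. Letting $t\to0$ we get $E\subset E+z$ for all $z\in Z$, which is the desired invariance.

\medskip

\textbf{Step 3 -- Sticking.} By Lemmas \ref{mono} and \ref{plane}, any blow-up of $E$ at $0$ is a trivial cone. The blow-down is $P$ by \eqref{unif}, so the blow-up cannot be $P$, again by Lemma \ref{mono}. Hence it is $W^-$ or $W^+$, and Lemma \ref{stick} applies.
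\end{proof}

We can now show that a solution close to $P$ has no boundary singularity at the origin, and that it looks two-dimensional at all smaller scales.

\begin{prop}\label{epsreg}
Let $E_j\to P$ be $\delta_j$-solutions with $\delta_j\to0$. Then $0\notin S(E_j)$ for large $j$. Moreover, for any $r_j\in(0,1]$, every limit of $E_j/r_j$ is invariant along $Z$.
\end{prop}

\begin{proof}
It suffices to argue along subsequences. Let $e^j$ denote the excess of $E_j$. By Lemma \ref{comp}, $e^j(R)\to0$ for each $R>0$. Hence
$$\rho_j:=\inf\{r>0\ |\ e^j\le\eps_1\mbox{ on }(r,1]\}\to0.$$
If $\rho_j=0$, we apply Lemma \ref{iter} with $r_1=0$. Then \eqref{growth} is impossible, so \eqref{decay} holds for all $r\le1$, and $0$ is a tangency point.

Assume that $\rho_j>0$, and let $G$ be a limit of $G_j:=E_j/\rho_j$. Its excess is at most $\eps_1$ on $(1,\infty)$. If $G$ were $P$, the excess of $G_j$ on $[\frac12,1]$ would be at most $\max\{o(1),2^{-s}\eps_1\}$, against the definition of $\rho_j$. By Proposition \ref{global}, $G$ coincides with $W^-$ or $W^+$ near $0$. By Lemma \ref{stick}, for large $j$ the set $G_j$ coincides with one of its obstacles in a fixed ball $B_c$. Thus $0$ is a sticking point of $E_j$.

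For the last statement we distinguish two cases. If $\rho_j/r_j$ is bounded, the limit satisfies the hypothesis of Proposition \ref{global}. If $\rho_j/r_j\to\infty$, the limit is $W^-$ or $W^+$ by what we just proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{stick} and Proposition \ref{epsreg}, a point of $\Gamma$ is outside $S$ if and only if one of its blow-ups is a trivial cone. A diagonal argument and the same two results show that $S$ is closed. They also show that, in the setting of Lemma \ref{comp},
\be\label{usc}
z_j\in S(E_j),\quad z_j\to z\qquad\Longrightarrow\qquad z\in S(E).
\ee

We now use Federer's dimension reduction, as in \cite[Section 10]{CRS}. Assume that $\mathcal H^d(S)>0$ for some $d\ge0$ with $d>n-3$. By \eqref{usc}, this property is inherited by a suitable blow-up at a point where $S$ has positive upper $\mathcal H^d_\infty$ density. A first blow-up gives a global solution, and a second one gives a cone.

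Suppose that this cone is invariant along a proper subspace $V$ of $Z$. Then $\mathcal H^d(V)=0$, and we may blow up at a point outside $V$. The new cone is invariant along a larger subspace. After finitely many steps we reach a cone which is invariant along $Z$ and has $S\ne\emptyset$. This contradicts Lemma \ref{plane}, and the claims on the size of $S$ follow.

Near $\p\Omega\setminus\Gamma$ the regularity of $\p E$ is given by Theorem \ref{cds}(a). It remains to show that interior singular points $x_j$ cannot converge to a point $z\in\Gamma\setminus S$. If they did, $z$ would be a tangency point. Let $z_j\in\Gamma$ be closest to $x_j$, and let $r_j:=|x_j-z_j|$. For $R_j:=|x_j-z|^{1/2}$ we have $(E-z_j)/R_j\to P$. By Proposition \ref{epsreg}, up to a subsequence,
$$G_j:=(E-z_j)/r_j\to G,\qquad(x_j-z_j)/r_j\to x\in(\p G\cap\ov H)\setminus Z,$$
and $G$ is a cylinder over a planar minimizer.

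The surface $\p G$ is $C^1$ near $x$. This follows from \cite{SV} if $x\in H$, and from Theorem \ref{cds}(a) if $x\in\p H$. So for large $j$ the set $G_j$ satisfies the hypotheses of Theorem \ref{cds}(b) or (c) in a small fixed ball around $x$, after a rotation and a dilation. Hence $x_j$ is a regular point, a contradiction.
\end{proof}

\section{Orders close to $\frac12$}

In this section we prove Theorem \ref{T2}. It is a consequence of the following classification.

\begin{prop}\label{cones}
There is $s_0(n,A)<\frac12$ such that, for $s_0<s<\frac12$, every global solution which is a cone is trivial.
\end{prop}

\begin{proof}
By Lemma \ref{plane} we may take $n\ge3$. Assume by contradiction that $E_j$ are nontrivial cones with $s_j\to\frac12$ and $a_j\to a$.

\medskip

\textbf{Step 1 -- The limit is a wedge.} Let $F_j$ agree with $P$ outside $\{x_1>a_jx_n\}$, and let $\phi\in C_c^\infty(\R^n)$, $0\le\phi\le1$. The superlevel sets of $\phi\chi_{F_j}+(1-\phi)\chi_{E_j}$ are admissible competitors for $E_j$. Write
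$$d\mu_j:=\frac{1-2s_j}{|x-y|^{n+2s_j}}\,dx\,dy,\qquad J_j(F):=\iint\phi(x)|\chi_F(x)-\chi_F(y)|\,d\mu_j.$$
Minimality, the coarea formula and the triangle inequality give
\be\label{glue}
J_j(E_j)\le J_j(F_j)+\iint|\phi(x)-\phi(y)|\,|\chi_{F_j}-\chi_{E_j}|(y)\,d\mu_j.
\ee
The functionals $J_j$ converge to $c_n\int\phi\,|\nabla\chi_F|$, both pointwise on sets of locally finite perimeter and in the sense of $\Gamma$-convergence. Sequences with locally bounded energy are precompact in $L^1_{loc}$, see \cite{Da,ADM}.

Taking $F_j=P$, we find a subsequence which converges to a cone $E_\infty$. The convergence is also in the Hausdorff distance, since the constant in \eqref{dens} is uniform as $s\to\frac12$ \cite{CV1}.

Let $F$ be a bounded perturbation of $E_\infty$ inside $H$. In \eqref{glue} we choose $\phi=1$ near $\ov{F\triangle E_\infty}$, and we let $F_j$ be the image of $F$ under $x\mapsto x+(a_j-a)x_ne_1$. The last term tends to a multiple of $\int|\nabla\phi|\,|\chi_F-\chi_{E_\infty}|=0$. Hence $E_\infty$ locally minimizes the classical perimeter in $\R^n$ among the sets equal to $P$ outside $H$.

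It follows that the part in $\ov H$ of the boundary current of $E_\infty$ is area minimizing, with boundary $Z$. Indeed, any competing current can be projected onto $\ov H$, and then replaced by a boundary by taking a level set, without increasing its mass. By the Hardt--Simon theorem \cite{HS}, this current is supported near $0$ on a smooth hypersurface, possibly with boundary. Being a cone of multiplicity one, it is a half-hyperplane.

Thus $E_\infty$ is a wedge with edge $Z$. Taking complements and reflecting in $x_n$ if necessary, we may assume that $E_\infty\supset P$.

\medskip

\textbf{Step 2 -- A lower bound for $E_j$.} If $E_\infty\ne P$, we let $\eps_j$ be a small positive constant independent of $j$. If $E_\infty=P$, we let $\eps_j$ be the height of $E_j$ in $D_1$. In this second case $0<\eps_j\to0$, and $|x_n|\le\eps_j|x'|$ on $E_j\triangle P$.

Let $\varphi$ be smooth. Suppose that a vertical translate of the subgraph of $\eps_j\varphi$ is contained in $E_j$ in a ball of fixed radius $\rho$, and touches $\p E_j$ at its center $x_j\notin\ov{\C W^+}$, with $x_j$ bounded. The contribution of this ball to $K_{E_j}(x_j)$ is at least
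$$\frac{c_n\,\rho^{1-2s_j}}{1-2s_j}\big(\eps_j\Delta\varphi(x_j')-C\eps_j^3\big)-C\eps_j.$$
In both cases the rest of the integral is $O(\eps_j)$ as $j\to\infty$. By \eqref{EL},
\be\label{visc}
\Delta\varphi(x_j')\le C\eps_j^2+o(1),
\ee
where $C$ depends only on $n$ and $\varphi$. The opposite inequality holds for contact from above, away from $\ov{W^-}$.

We claim that, possibly after another reflection, there are $\eta_j\to0$ such that
\be\label{low}
E_j\supset\{x_n<\eps_j((x_1)_+-\eta_j)\}\quad\mbox{in }D_4.
\ee
If $E_\infty\ne P$, this follows from the Hausdorff convergence.

Let $E_\infty=P$. Denote by $\ov u$ the upper relaxed limit of $x_n/\eps_j$ over $\ov{E_j}$, and by $\underline u$ the lower relaxed limit over $\ov{\C E_j}$. These functions of $x'$ are homogeneous of degree one, vanish in $\{x_1<0\}$, and satisfy $-|x'|\le\underline u\le\ov u\le|x'|$.

By \eqref{visc}, $\underline u$ is superharmonic at the points where $x_1>0$ or $\underline u<0$. Likewise $\ov u$ is subharmonic where $x_1>0$ or $\ov u>0$. In particular $\ov u_+$ and $\underline u_-$ are subharmonic in $\R^{n-1}$. By the mean value inequality they vanish on $\{x_1=0\}$, so $\ov u=\underline u=0$ there.

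We also have $\ov u=\underline u$ in $\{x_1>0\}$. To see this we use \cite[Theorem 1]{CV2}: an $s$-minimal boundary which is flat enough in some direction is a graph in that direction, and the flatness required is uniform as $s\to\frac12$. We apply it in all directions close to $e_n$. It follows that, over a small ball $B'$ in $\{x_1>0\}$, $\p E_j$ is the graph of a smooth function $u_j$ with uniformly bounded gradient. Integrating the equation $K_{E_j}=0$ in the vertical variable, we get
$$p.v.\int_{B'}\big(u_j(y')-u_j(x')\big)\,k_j(x',y')\,dy'=O(\eps_j)\quad\mbox{in }\tfrac12B'.$$
The kernels $k_j$ are symmetric and uniformly comparable to $|x'-y'|^{-n-2s_j}$. The interior H\"older estimate for such equations is uniform as the order tends to two \cite{Co}. So the functions $u_j/\eps_j$ are equicontinuous, and $\ov u=\underline u$.

The common limit is continuous, harmonic in $\{x_1>0\}$, zero elsewhere, and of linear growth. Hence it is a multiple of $(x_1)_+$. By the choice of $\eps_j$ it is $\pm(x_1)_+$, and \eqref{low} is proved.

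\medskip

\textbf{Step 3 -- $E_j$ contains a tilted half-space.} For $y\in Z\cap B_1$ let
$$\varphi(x'):=\frac{x_1}2+\frac1{8n}\big(nx_1^2-|x''-y''|^2\big).$$
Then $\Delta\varphi=\frac1{2n}$, and in $B_2'(y')$
$$\varphi\le(x_1)_+-\frac{|x_1|}4-\frac{|x''-y''|^2}{8n}.$$
Suppose that $\eps_j\varphi(x')-x_n$ has a positive supremum on $\C E_j\cap D_4\cap\{|x'-y'|<2\}$. By \eqref{low}, it is attained at a point $x\in\p E_j$ with $|x'-y'|<1$. If $x_n\ge0$, then $\varphi(x')>0$, hence $x_1>0$ and $x_n\le\eps_jx_1$. Since $\eps_jA<1$, we have $x\notin\ov{\C W^+}$ in any case. This contradicts \eqref{visc}, because $\eps_j$ is small.

Taking $x''=y''$ and using that $E_j$ is a cone, we conclude that $E_j\supset\{x_n<\eps_jx_1/2\}$ for large $j$.

\medskip

\textbf{Step 4 -- Conclusion.} Fix such a $j$. Let $V$ be the largest wedge with edge $Z$ such that $W^-\subset V\subset E_j$. One of its faces is $\p P\setminus H$, and by Step 3 its opening is larger than $\pi$. Since $E_j\ne W^+$, the other face lies in $H$.

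By maximality, there are points of $\C E_j$ whose angle around $Z$ tends to the angle of this face. We translate along $Z$ and dilate, so that these points have $x''=0$ and unit length. By Lemma \ref{comp} we obtain a global solution $G\supset V$, of order $s_j$, whose boundary touches $\p V$ at a point $x\in H$. Then $K_G(x)\ge K_V(x)>0$, which contradicts \eqref{EL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $z\in\Gamma$. A blow-up at $0$ of a blow-up of $E$ at $z$ is again a blow-up of $E$ at $z$. It is a cone by Lemma \ref{mono}, and it is trivial by Proposition \ref{cones}. Hence $z\notin S$. The last statement follows from Theorem \ref{T1}.
\end{proof}

We also obtain a Bernstein type theorem in the half-space, with no restriction on the dimension.

\begin{cor}
If $s_0(n,A)<s<\frac12$, then every global solution depends only on $x_1$ and $x_n$.
\end{cor}

\begin{proof}
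All blow-downs are trivial cones. If one of them is $W^\pm$, then $E=W^\pm$ by Lemma \ref{stick}. Otherwise $e(r)\to0$ as $r\to\infty$, and Proposition \ref{global} applies.
\end{proof}

\section{Generic sticking}

Here $s\in(0,\frac12)$ is arbitrary. Theorem \ref{T3} follows from a Hopf lemma at tangency points.

\begin{lem}\label{hopf}
Let $E\subset E'$ be minimizers in $\Omega$ whose data agree near $z\in\Gamma$. If $z$ is a tangency point of both, then $E=E'$.
\end{lem}

\begin{proof}
Let $Q:=B'_{1/2}(e_1)$. There are $\mu\in(0,\frac14)$ and $\psi\in C_c^\infty(\{x_1>0\})$ such that
$$0\le\psi\le1,\qquad\psi\ge\mu\ \mbox{ on }\mu Q,\qquad\Delta^\sigma\psi\ge c>0\ \mbox{ on }\operatorname{supp}\psi\setminus Q.$$
Indeed, $\psi_0:=(1-|x'-e_1|^2)_+^\sigma$ satisfies $\Delta^\sigma\psi_0\ge-C$ in $\R^{n-1}$, and $\psi_0\ge c\mu^\sigma$ on $\mu Q$. We add a large bump supported in $Q$, multiply by a small constant, and choose $\mu$ using that $\sigma<1$. Finally we replace $\psi_0$ by a mollification of a small translate in the direction $e_1$.

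Let $z=0$, and assume that $E\ne E'$. Fix a ball $O\Subset\{x_1>0\}$ which contains $\operatorname{supp}\psi$. By Theorem \ref{cds}(b), for small $r$ the sets $E/r$ and $E'/r$ are subgraphs in $O\times(-1,1)$ of smooth functions $u\le u'$. Both functions tend to zero in $C^{1,\sigma}(O)$ as $r\to0$. Moreover $u<u'$, since at a contact point we would have $K_E<K_{E'}$. Hence
$$m(r):=\inf_Q\,(u'-u)>0,\qquad m(r)\to0\ \mbox{ as }r\to0.$$
We reach a contradiction by showing that $m(\mu r)\ge m(r)$ for all small $r$.

Let $\tau$ be the largest number such that $u+\tau\psi\le u'$, and let $x'$ be a contact point. Since $\psi\ge\mu$ on $\mu Q$, we have $m(\mu r)\ge\tau$. If $x'\in Q$, then $\tau\ge m(r)$ and we are done.

Suppose that $x'\notin Q$. For $0\le t\le\tau$, let $F_t$ be obtained from $E/r$ by replacing $u$ with $u_t:=u+t\psi$, and set $x_t:=(x',u_t(x'))$. Then
\begin{align*}
K_{F_t}(x_t)={}&2\,p.v.\int_O\int_0^{u_t(y')-u_t(x')}\frac{d\xi\,dy'}{(|y'-x'|^2+\xi^2)^{\frac{n+2s}2}}\\
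&+2\int_{\C(O\times(-1,1))}\frac{\chi_{E/r}(y)-\chi_{\{y_n<u_t(x')\}}(y)}{|y-x_t|^{n+2s}}\,dy.
\end{align*}
We differentiate in $t$. As $r\to0$ we have $u_t\to0$ in $C^{1,\sigma}(O)$, where $\sigma>2s$, and $E/r\to P$ in $L^1_{loc}$. Therefore
$$\frac d{dt}K_{F_t}(x_t)=2\Delta^\sigma\psi(x')+o(1)>0.$$
Since $K_{F_0}(x_0)=0$, we find $K_{F_\tau}(x_\tau)>0$. On the other hand $F_\tau\subset E'/r$, and the two boundaries touch at $x_\tau$. Hence $K_{F_\tau}(x_\tau)\le0$, and this case cannot occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $t<t'$. The sets $E^t\cap E^{t'}$ and $E^t\cup E^{t'}$ are admissible for the data $E_0^t$ and $E_0^{t'}$ respectively. The identity \eqref{cut}, written for $\Ps_\Omega$, then gives
$$L(E^t\setminus E^{t'},E^{t'}\setminus E^t)=0.$$
The second set has positive measure, so $E^t\subsetneq E^{t'}$. By Lemma \ref{hopf}, the sets of tangency points of the $E^t$ are pairwise disjoint. They are Borel subsets of $\Gamma$, and thus at most countably many of them have positive $\mathcal H^{n-2}$ measure. Finally, $\mathcal H^{n-2}(S(E^t))=0$ for every $t$ by Theorem \ref{T1}, and the set of sticking points is open by definition.
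\end{proof}

\end{document}
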